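\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand\sE{{\cal E}}
\newcommand\sF{{\cal F}}
\newcommand\sG{{\cal G}}
\newcommand\sH{{\cal H}}
\newcommand\sN{{\cal N}}
\newcommand\sO{{\cal O}}
\newcommand\sY{{\cal Y}}
\newcommand\bC{{\mathbb C}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\newcommand\bP{{\mathbb P}}
\newcommand\gm{{\mathfrak m}}
\newcommand\rk{{\rm rk}\,}
\newcommand\proof{{\noindent\bf Proof.\ }}
\newcommand\proofof[1]{{\noindent\bf Proof of #1.\ }}
\newcommand\qed{{\hspace*{\fill}Q.E.D.\vskip12pt plus 1pt}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{re}[theorem]{Remark}
\newenvironment{remark}{\begin{re}\em}{\end{re}}

\begin{document}
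\title{Stability of the cotangent bundle and large fundamental groups
in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $X_n$ be a projective manifold, that is, a smooth connected projective
variety of dimension $n\geq1$. The ground field $k$ is either $\bC$ or an
algebraically closed field of characteristic $p>0$, and $\pi_1$ denotes the
topological fundamental group in the first case, the \'etale one in the second.
The group $\pi_1(X)$ is {\it large} if $\pi_1(C)\to\pi_1(X)$ has infinite image
for every non-constant map $C\to X$ from a smooth projective curve. For $k$
uncountable, it is {\it generically large} if this holds for the curves through
a very general point. Over $\bC$ these conditions mean that the universal cover
does not contain, respectively is not covered by, compact subvarieties of
positive dimension.

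Campana and Peternell [CP11] proved over $\bC$ that $X$ is of general type if
$\pi_1(X)$ is generically large and $\chi(\sO_X)\ne0$, and that $K_X$ is then
ample if $\pi_1(X)$ is large. Their proof rests on Hodge symmetry and on the
generic semi-positivity of $\Omega^1_X$. Both fail in characteristic $p$.
Nevertheless we prove:

\begin{theorem}\label{A} Let $X_n$ be a projective manifold.\\
(1) Suppose that $\pi_1(X)$ is large, in any characteristic. Then $K_X$ is nef
and every Chern number satisfies
$$|c_{i_1}(X)\cdots c_{i_s}(X)|\leq(2n+2)^n\,K_X^n .$$
Either $K_X$ is ample, or all Chern numbers of $X$ vanish, and with them
$\chi(\sO_X)$.\\
(2) Suppose that ${\rm char}\,k=p>0$, that $n\leq3$, and that $\pi_1(X)$ is
generically large. If $\chi(\sO_X)\neq0$, then $K_X$ is big.
\end{theorem}

\noindent The first part comes from a positivity property of the cotangent
bundle which seems to be new even over $\bC$. Ramified covers show that
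$\Omega^1_X$ need not be nef when the universal cover is Stein [Wa22]. One copy
of $K_X$ always repairs this.

\begin{theorem}\label{B} Let $X$ be a projective manifold with large
fundamental group, in any characteristic. Then $\Omega^q_X\otimes K_X$ is nef
for $0\leq q\leq n$.
\end{theorem}

\noindent For $q=1$ no smaller multiple of $K_X$ will do, as double covers of
abelian varieties show. The second part of Theorem \ref{A} uses the following
extension of [CP11, Theorem 0.2] to every characteristic and every dimension.
Uniruledness is not required to be separable.

\begin{theorem}\label{C} Let $X$ be a projective manifold in characteristic
$p>0$ which is not uniruled, and let $\sF\subset\Omega^q_X$ be a subsheaf of rank
$r>0$. Then $\frac{pr}{p-1}K_X-\det\sF$ is pseudo-effective. In particular $K_X$
is big if $\det\sF$ is big.
\end{theorem}

\noindent Uniruled manifolds have to be excluded because of Koll\'ar's examples
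[Ko95]. The same method gives the optimal form, in characteristic $p$, of the
theorem on quotient sheaves [CP11, Theorem 0.3].

\begin{theorem}\label{D} Let $X$ be a projective manifold in characteristic
$p>0$ which is not uniruled, and let $Q$ be a torsion free quotient of
$(\Omega^1_X)^{\otimes m}$ of rank $r$. Then
$$\det Q+\frac{mr}{p-1}\,K_X$$
is pseudo-effective. For $m=1$ the factor $r$ can be omitted. The constant
$1/(p-1)$ cannot be lowered for any $p$, any $m\geq1$ and any $n\geq2$.
\end{theorem}

\noindent The complex statement corresponds to $p=\infty$. Over $\bC$ it was
extended to orbifold pairs and foliations by Campana and P\u aun [CPa19], and to
K\"ahler manifolds through the work of Ou [Ou25] and Cao and P\u aun [CaP25].
The recent preprints [OAI26a], [OAI26b] announce abundance and the conjecture of
[CP11] on the Kodaira dimension, in characteristic zero. Together with Koll\'ar's
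structure theory [Ko93], abundance offers another route to the alternative in
Theorem \ref{A}(1) over $\bC$. None of these results is used here.

In characteristic $p$, the method of Miyaoka [Mi87], [SB92] bounds the degree of
a {\it foliation} by $\deg K_X/(p-1)$, and Ekedahl [Ek87] showed that foliations
of positive degree do occur on non-uniruled manifolds. The difficulty is that the
positive part of $T_X$ may only appear after a Frobenius pull-back, and is then
not a foliation. Langer [La15] overcame this for $K_X$ of degree zero and
$p\geq(n-1)(n-2)$. We remove both restrictions by minimizing the degree of the
canonical class over suitable purely inseparable covers of $X$.

Two limitations should be stated. Theorem \ref{A} is proved for smooth $X$,
whereas [CP11] allows mild singularities. And in dimension $n\geq4$ we obtain
Theorem \ref{A}(2) only under an additional hypothesis, see Theorem \ref{gen}.

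\tableofcontents

\section{Uniruledness criteria in positive characteristic}

In this section ${\rm char}\,k=p>0$. Let $Y$ be a normal $\bQ$-factorial
projective variety. A {\it movable class} is a linear form $\alpha$ on
$N^1(Y)_\bR$ which is non-negative on effective divisors. By duality, a divisor
is pseudo-effective if and only if all movable classes are non-negative on it. We
fix $\alpha$ and write $\deg\sE=c_1(\sE)\cdot\alpha$. In slope computations
sheaves are torsion free and subsets of codimension $2$ are ignored. The absolute
Frobenius is denoted by $F$.

\begin{definition} A perfect subsheaf $W$ of $\sE$ is a subspace of the generic
fiber of $\sE$, extended to the perfect closure of $k(Y)$. If $W$ is defined over
$k(Y)^{1/p^e}$, it corresponds to a saturated subsheaf $W_e\subset F^{e*}\sE$. We
put
$$\deg W=p^{-e}\deg W_e,\qquad\mu(W)=\deg W/\rk W.$$
\end{definition}

\noindent These numbers do not depend on $e$. Semi-stability with respect to
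perfect subsheaves is what is usually called strong semi-stability.

\begin{proposition}\label{hn}
\begin{enumerate}
\item Every $\sE$ has a Harder-Narasimhan filtration by perfect subsheaves. We
list its slopes with multiplicity as
$\mu_{\max}(\sE)=\tau_1\geq\ldots\geq\tau_{\rk\sE}=\mu_{\min}(\sE)$.
\item Passing to a subsheaf does not increase $\mu_{\max}$, and passing to a
quotient does not decrease $\mu_{\min}$. So ${\rm Hom}(\sE,\sE')=0$ if
$\mu_{\min}(\sE)>\mu_{\max}(\sE')$.
\item The slopes of $F^*\sE$, $\sE^*$ and $\sE\otimes\sE'$ are the numbers
$p\tau_i$, $-\tau_i$ and $\tau_i+\tau'_j$. Those of $S^q\sE$ and of
$\bigwedge^q\sE$ are the sums of $q$ of the $\tau_i$, with and without
repetition of indices.
\end{enumerate}
\end{proposition}

\noindent For ample polarizations this is due to Langer [La04] and to Ramanan and
Ramanathan [RR84]. The case of a movable class is treated in Section
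\ref{slopes}. We denote by $\deg^+\sE$ the sum of the positive slopes of $\sE$.
It is the largest degree of a perfect subsheaf, the zero subsheaf included.

We need the criterion of [BDPP13] for singular varieties. Since no resolution is
available, we resolve along one curve at a time by N\'eron's smoothening
process, see [BLR90, 3.3].

\begin{proposition}\label{bb} Let $Y_n$ be a normal projective variety with $K_Y$
$\bQ$-Cartier. If $K_Y$ is not pseudo-effective, then $Y$ is uniruled.
\end{proposition}

\proof We may assume that $k$ is uncountable. Let $\pi:Y'\to Y$ be the normalized
blow-up of the Fitting ideal ${\rm Fitt}_n(\Omega^1_Y)$, and let $E$ be the
Cartier divisor which this ideal defines on $Y'$. It lies over ${\rm Sing}\,Y$,
so $\pi_*E=0$, and therefore $\pi^*K_Y+nE$ is not pseudo-effective. The duality
theorem of [BDPP13] holds for projective varieties in any characteristic
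[FL17, 2.22]: a divisor which is not pseudo-effective is negative on the complete
intersection curves of suitable very ample divisors on some birational model. So
through a very general point $y\in Y$ there is a non-constant map $f:C\to Y$ from
a smooth projective curve whose lift to $Y'$ satisfies
$$(\pi^*K_Y+nE)\cdot C<0.\eqno(*)$$
The torsion of $f^*\Omega^1_Y$ has length $E\cdot C$, because Fitting ideals
commute with pull-back. If $aK_Y$ is Cartier, the map
$(\bigwedge^n\Omega^1_Y)^{\otimes a}\to\sO_Y(aK_Y)$ shows that
$\deg(f^*\Omega^1_Y/{\rm torsion})\leq K_Y\cdot C$.

Let $\sigma$ be the graph of $f$ in $\sY=C\times Y$. Its conormal sheaf is
$M=f^*\Omega^1_Y$. Suppose that $M$ has torsion at $c\in C$. Let $t$ be a local
parameter at $c$, and let $y_1,\ldots,y_N$ be minimal generators of the ideal of
$\sigma$ at $\sigma(c)$. Then $\hat M_c=k[[t]]^N/R$, where $R$ consists of the
linear parts in $y$ of the formal relations $g(t,y)=0$. By minimality $R$ is
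divisible by $t$. Blow up the point $\sigma(c)$. The ideal of the strict transform
of $\sigma$ is generated by the $y_i'=y_i/t$, and these satisfy the relations
$t^{-2}g(t,ty')=0$. So the new conormal module is a quotient of
$k[[t]]^N/t^{-1}R$ of the same rank $n$. Its torsion is thus strictly shorter.
The torsion free part has been tensored with $\sO_C(c)$, so its degree has grown
by $n$.

After at most $E\cdot C$ such steps the conormal sheaf is locally free. The new
family $\sY\to C$ is then smooth along $\sigma$, and by $(*)$ the normal bundle of
$\sigma$ has positive degree. After base change by the $e$-th Frobenius of $C$
this degree is at least $p^e$. Fix $c_0$ with $f(c_0)=y$. The deformations of the
section which fix its value at $c_0$ form a family of dimension at least
$p^e-ng(C)$ [Ko96, II.1], which is positive for large $e$. Distinct sections give
distinct maps to $Y$. By bend-and-break [Ko96, II.5] there is a rational curve
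through $y$.
\qed

A {\it foliation} on $Y$ is a saturated subsheaf $\sH\subset T_Y$ which is closed
under brackets and $p$-th powers. It has a normal quotient $\rho:Y\to Z=Y/\sH$,
with $k(Y)^p\subset k(Z)\subset k(Y)$. By [Ek87] there is an exact sequence
\begin{equation}\label{seq}
0\to T_Y/\sH\to\rho^*T_Z\to F^*\sH\to0,
\end{equation}
and so
\begin{equation}\label{can}
\rho^*K_Z=K_Y-(p-1)\,c_1(\sH)=pK_Y+(p-1)\,c_1(T_Y/\sH).
\end{equation}

The second fundamental form of the Cartier connection is the usual tool for
bounding Frobenius instability, see [La04]. We use the fact that its kernel is
always a foliation.

\begin{lemma}\label{stab} Let $W$ be a step of rank $j$ in the Harder-Narasimhan
filtration of $\sE$, with gap $g=\tau_j-\tau_{j+1}>0$. If $W$ is not defined over
$k(Y)$, then there is a foliation $\sH\ne T_Y$ with
$\mu_{\max}(T_Y/\sH)\leq-pg$.
\end{lemma}

\proof Let $e\geq1$ be minimal such that $W$ comes from a subsheaf
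$W_e\subset F^{e*}\sE$. By Cartier descent $W_e$ is not preserved by the
canonical connection $\nabla$ of $F^*(F^{(e-1)*}\sE)$. So the $\sO_Y$-linear map
$$T_Y\to{\cal H}om(W_e,F^{e*}\sE/W_e),\qquad v\mapsto\nabla_v,$$
is non-zero. Its kernel $\sH$ consists of the $v$ with $\nabla_vW_e\subset W_e$.
It is a foliation, since $\nabla_{[v,w]}=[\nabla_v,\nabla_w]$ and
$\nabla_{v^p}=(\nabla_v)^p$. Finally $T_Y/\sH$ embeds in a sheaf with
$\mu_{\max}=-p^eg$, by Proposition \ref{hn}(3).
\qed

\begin{theorem}\label{key} Let $X_n$ be a normal $\bQ$-factorial projective
variety which is not uniruled. Then for every movable class
$$(p-1)\deg^+T_X\leq\deg K_X.$$
\end{theorem}

\proof Every field $L$ with $k(X)^{p^a}\subset L\subset k(X)^{1/p^a}$ for some
$a$ is the function field of a normal projective variety $Y$ homeomorphic to $X$.
Call such a $Y$ a {\it model}. All models are $\bQ$-factorial, and none is
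uniruled. Pull-back along the inclusions of fields identifies their spaces
$N^1_\bR$, so $\alpha$ defines compatible degrees on all of them. By Proposition
\ref{bb}, $\deg K_Y\geq0$ for every model. We put
$$\Phi(Y)=\deg K_Y-(p-1)\deg^+T_Y$$
and have to show that $\Phi(X)\geq0$.

\vskip.2cm\noindent
(1) {\it Suppose that a step of the Harder-Narasimhan filtration of $T_Y$, with
gap $g$, is not defined over $k(Y)$. Then there is a model $Y'$ with
$\Phi(Y')\leq\Phi(Y)$ and $\deg K_{Y'}\leq\deg K_Y-g$.}

Take $\sH$ as in Lemma \ref{stab}, and put $\sN=T_Y/\sH$, $\nu=-\deg\sN\geq pg$
and $Z=Y/\sH$. All slopes of $\sN$ are negative. So the positive part of $T_Y$
lies in $\sH$, and $\deg^+\sH=\deg^+T_Y$. Take the inverse image in (\ref{seq}) of
the positive part of $F^*\sH$. Together with (\ref{can}) this gives
$$\deg^+T_Z\geq p\deg^+T_Y-\nu,\qquad\deg K_Z=p\deg K_Y-(p-1)\nu.$$
Hence $\Phi(Z)\leq p\,\Phi(Y)$. Let $Y'$ be the model with function field
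$k(Z)^{1/p}$. The $p$-th power map identifies the schemes $Y'$ and $Z$ and their
tangent sheaves, and degrees on $Y'$ are those on $Z$ divided by $p$. So
$\Phi(Y')\leq\Phi(Y)$ and $\deg K_{Y'}=\deg K_Y-(p-1)\nu/p\leq\deg K_Y-g$.

\vskip.2cm\noindent
(2) Let $\varepsilon>0$. Among the models with $\Phi(Y)\leq\Phi(X)$ choose one
for which $\deg K_Y$ exceeds the infimum by less than $\varepsilon$. By (1), every
step of the filtration of $T_Y$ with gap at least $\varepsilon$ is defined over
$k(Y)$.

Let $\tau_1\geq\ldots\geq\tau_n$ be the slopes of $T_Y$. Then $\tau_n\leq0$, since
$\deg K_Y\geq0$. Let $j$ be the largest index with $\tau_j>0$ and
$\tau_j-\tau_{j+1}\geq\varepsilon$, and let $W\subset T_Y$ be the step of rank
$j$. If there is no such index, let $j=0$ and $W=0$. Every $\tau_i$ with $i>j$ is
less than $n\varepsilon$, so
$$\deg W\geq\deg^+T_Y-n^2\varepsilon.$$
Moreover $W$ is a foliation. Indeed, if $W\neq0$, the slopes of $W\otimes W$ and
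of $F^*W$ are at least $2\tau_j>\mu_{\max}(T_Y/W)$. So the bracket
$W\otimes W\to T_Y/W$ vanishes. The $p$-th power then induces a linear map
$F^*W\to T_Y/W$, which vanishes too. Now (\ref{can}) gives
$$0\leq\deg K_{Y/W}=\deg K_Y-(p-1)\deg W\leq\Phi(X)+(p-1)n^2\varepsilon,$$
and $\varepsilon$ is arbitrary.
\qed

\noindent In degree zero we obtain the theorem of [La15] without its restriction
on $p$.

\begin{corollary} Let $X$ be a projective manifold which is not uniruled. If
$K_X\cdot\alpha=0$, then $T_X$ is strongly $\alpha$-semi-stable.
\end{corollary}

\proof The slopes of $T_X$ have sum zero, and none is positive.
\qed

\section{A criterion for general type}

\subsection{Subsheaves and quotients}

\proofof{Theorem \ref{C} and of the inequalities in Theorem \ref{D}}
Fix a movable class and let $d=\deg K_X\geq0$. By Theorem \ref{key} the negative
slopes of $\Omega^1_X$ have sum at least $-d/(p-1)$. All slopes together have sum
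$d$, so the positive ones have sum at most $pd/(p-1)$. By Proposition \ref{hn}(3),
\begin{equation}\label{mu}
\mu_{\max}(\Omega^q_X)\leq\frac{pd}{p-1},\qquad
\mu_{\min}\big((\Omega^1_X)^{\otimes m}\big)\geq-\frac{md}{p-1}.
\end{equation}
Hence $\deg\sF\leq prd/(p-1)$ and $\deg Q\geq-mrd/(p-1)$. If $m=1$, then
$Q^*\subset T_X$, and so $\deg Q\geq-\deg^+T_X\geq-d/(p-1)$. As the movable class
is arbitrary, the divisors in the two theorems are pseudo-effective.
\qed

\subsection{Optimality}

We complete the proof of Theorem \ref{D} with inseparable cyclic covers, as used
in [Ek87] and [Ko95]. Let $A$ be an abelian surface, $L$ a very ample line bundle
and $s\in H^0(A,L^p)$ a general section. Then $ds\in H^0(\Omega^1_A\otimes L^p)$
has finitely many zeroes. So the surface $S_0=\{z^p=s\}$ in the total space of $L$
has isolated singularities and is normal. By adjunction $K_{S_0}=(p-1)L$, where
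we omit pull-backs. The vector field $\partial/\partial z$ is tangent to $S_0$, and
defines a surjection $\Omega^1_{S_0}\to L^{-1}$.

Let $S\to S_0$ be a desingularization. It is generically finite over $A$, hence
not uniruled. Let $Q$ be the induced torsion free quotient of rank one of
$\Omega^1_S$. The exceptional curves are orthogonal to $L$, so on $S$
$$(m\det Q+mc\,K_S)\cdot L=m\big(c(p-1)-1\big)L^2.$$
This is negative for $c<1/(p-1)$, and $Q^{\otimes m}/{\rm torsion}$ is a quotient
of $(\Omega^1_S)^{\otimes m}$. For $n>2$ take the product of $S$ with an abelian
variety.

\section{Large fundamental groups}

In this section the characteristic is arbitrary and $\pi_1(X)$ is large.
Pull-backs to covers are omitted from the notation.

\subsection{Jets on covers}

In characteristic $p$, a {\it cover} is a connected finite \'etale Galois cover
$Y\to X$, and every section on $Y$ is called {\it admissible}. Over $\bC$, the
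cover $Y$ is the universal cover, and a holomorphic section is {\it admissible} if
it is $L^2$ for metrics pulled back from $X$. By the Cauchy estimates such a
section tends to zero at infinity, with all its derivatives.

Over $\bC$, the principle that local positivity becomes unbounded on large covers
goes back to [Ko93] and [Ta01]; see also [DD14]. We need the following form of it.

\begin{lemma}\label{jets} There is an ample line bundle $H$ on $X$ with the
following property. For every $x\in X$ and every integer $t\geq1$ there are
$m\geq1$, a cover $Y$ and a point $y$ over $x$ such that the admissible sections
of $K_X+mH$ on $Y$ surject onto $\sO_y/\gm_y^{tm}$.
\end{lemma}

\proof (1) {\it Characteristic $p$.} Let $A$ be very ample and such that
$H=K_X+(n+1)A$ is ample. For any cover $\rho:Y\to X$, the sections of $H$ on $Y$
take arbitrary values on each fiber of $\rho$. This is the argument of [Ke08]: by
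Serre vanishing, $\rho_*F^e_*K_Y\otimes A^{n+1}$ is $0$-regular for large $e$,
hence globally generated, and the trace maps it onto $\rho_*\rho^*H$.

For a pointed cover $(Y,y)$ of $(X,x)$ let $V_Y=H^0(Y,H\otimes\gm_y^{t+1})$. Its
codimension in $H^0(Y,H)$ is at most $\binom{n+t}{n}$. The ideal generated by
$V_Y$ in $\hat\sO_{Y,y}=\hat\sO_{X,x}$ increases with $Y$. So it is constant on
the covers which dominate some $(Y_0,y_0)$.

We claim that $y_0$ is an isolated base point of $V_{Y_0}$. Otherwise there is a
non-constant map $(C,c)\to(Y_0,y_0)$ from a smooth projective curve into the base
locus. Let $Y$ dominate $Y_0$, and let $C'$ be the component of
$C\times_{Y_0}Y$ through $(c,y)$. By the choice of $Y_0$, the space $V_Y$ vanishes
on the formal germ of $C'$ at $(c,y)$, hence on $C'$. The fiber of $C'$ over $c$
consists of $\deg(C'/C)$ points of $Y$ over $x$, and these impose independent
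conditions on $H^0(Y,H)$. So $\deg(C'/C)\leq\binom{n+t}{n}$ for all $Y$. This
means that $\pi_1(C)$ has finite image in $\pi_1(X)$, a contradiction.

Let $E$ be the exceptional divisor of the blow-up of $Y_0$ at $y_0$. By the claim,
$H-(t+1)E$ is nef, and so $H-tE$ is ample. Serre vanishing for
$K_X+m(H-tE)$ gives the assertion.

\vskip.2cm\noindent
(2) {\it The complex case.} We use the $L^2$ existence theorem for $\bar\partial$
on the complete K\"ahler manifold $Y$ [De82]. It shows that for $H$ sufficiently
ample the Hilbert space of $L^2$ sections of $H$ on $Y$ has no base point. Fix a
metric $h$ of positive curvature on $H$, and let $b=\sum|s_i|_h^2$, the sum being
over an orthonormal basis. This function is continuous, positive and invariant,
so it is bounded above and away from zero.

Let $b'\leq b$ be the analogous function for the subspace of sections which
vanish to order at least $2t+n$ at $y$. This subspace has finite codimension, so
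$b-b'$ tends to zero at infinity. Thus the analytic set $\{b'=0\}$ is compact, and
therefore finite. The metric $h^2/b'$ on $2H$ has curvature at least that of $h$.
Multiply a local holomorphic section of $K_X+2H$ at $y$ by a cut-off function
whose support contains no other zero of $b'$, and correct it by solving
$\bar\partial$ for this metric. The correction is $L^2$ for $h^2$ as well. It
vanishes at $y$ to order greater than $2t$, because $b'=O(|z|^{2(2t+n)})$. This
proves the assertion with $m=2$.
\qed

\subsection{The cotangent bundle on curves}

As in [BM16], we work on the infinitesimal neighborhoods of the graph of a curve.
A subbundle of $f^*T_X$ need not be tangent to any formal subvariety. But it
always defines a weighted order of vanishing with weights $1$ and $2$, and this is
enough.

\begin{proposition}\label{curve} Let $f:C\to X$ be a non-constant map from a
smooth projective curve, and let $0\to S\to f^*\Omega^1_X\to Q\to0$ be an exact
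sequence of vector bundles. Then
$$2\deg Q+\deg S\geq0.$$
Equivalently $\deg Q\geq-K_X\cdot C$, or again $\deg S\leq2K_X\cdot C$.
\end{proposition}

\proof Let $I\subset\sO_{C\times X}$ be the ideal of the graph of $f$, so that
$I/I^2=f^*\Omega^1_X$. Let $J\subset I$ be the inverse image of $S$, and put
$$I_\ell=\sum_{a+2b\geq\ell}I^aJ^b\supset I^\ell.$$
Locally $I$ is generated by relative coordinates $u_i,v_j$, where the $v_j$ give a
basis of $S$ and the $u_i$ a basis of $Q$. If the $u_i$ have weight $1$ and the
$v_j$ weight $2$, then $I_\ell$ is generated by the monomials of weight at least
$\ell$.

Fix $c\in C$ and an integer $t\geq1$. Apply Lemma \ref{jets} at $x=f(c)$, and put
$M=K_X+mH$ and $\ell=tm$. Consider the vector bundle
$$\sG={\rm pr}_{C*}\big({\rm pr}_X^*M\otimes\sO_{C\times X}/I_\ell\big).$$
We claim that $\deg\sG\geq0$. Let $C'$ be the component of $C\times_XY$ through
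$(c,y)$. Since $Y\to X$ is \'etale, the jets of a section of $M$ on $Y$ define a
section of $\sG$ on $C'$. The fiber of $\sG$ at $c$ is a quotient of
$M\otimes\sO_x/\gm_x^\ell$, so the admissible sections generate it. Taking a
determinant, we obtain a non-zero section $\sigma$ of $\det\sG$ on $C'$. In
characteristic $p$ the curve $C'$ is projective, and the claim follows. Over
$\bC$ the map $C'\to Y$ is proper, so $\sigma$ tends to zero at infinity. If
$\deg\sG$ were negative, then $\det\sG$ would have a metric of negative curvature.
The function $\log|\sigma|$ would be strictly subharmonic and would attain its
maximum, which is impossible.

On the other hand, the $I$-adic filtration of $\sG$ has a refinement with graded
pieces
$$f^*M\otimes S^a(Q)\otimes S^b(S),\qquad a+2b<\ell.$$
Among the monomials of weight less than $\ell$ in $n$ variables, the exponent of a
variable of weight $w$ has average $\ell/((n+1)w)+o(\ell)$; this is the formula for
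the barycenter of a simplex. Therefore
$$0\leq\frac{\deg\sG}{\ell\,\rk\sG}=\frac{(K_X+mH)\cdot C}{tm}
+\frac1{n+1}\Big(\deg Q+\frac12\deg S\Big)+o(1).$$
Now let $t\to\infty$.
\qed

\proofof{Theorem \ref{B}} We use Proposition \ref{hn} on the curve $C$. Over $\bC$
it is classical, with ordinary subsheaves and without the statement on $F^*$.
Apply Proposition \ref{curve} to $f$ and, in characteristic $p$, to its
compositions with powers of the Frobenius. Taking $Q=0$ shows that $K_X$ is nef.
Taking for $Q$ the negative part of $f^*\Omega^1_X$ shows that the negative slopes
have sum at least $-K_X\cdot C$. Hence
\begin{equation}\label{two}
\mu_{\min}(f^*\Omega^q_X)\geq-K_X\cdot C,\qquad
\mu_{\max}(f^*\Omega^1_X)\leq2K_X\cdot C.
\end{equation}
So every quotient line bundle of $f^*(\Omega^q_X\otimes K_X)$ has non-negative
degree.
\qed

\begin{remark} Let ${\rm char}\,k\neq2$ and $n\geq2$. Let $X\to A$ be a double
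cover of an abelian variety, branched along a smooth ample divisor. Then
$\pi_1(X)$ is large, and $K_X$ is the class of the ramification divisor $R$. The
bundle $\Omega^1_X|_R$ has the quotient $\Omega^1_{X/A}=\sO_R(-K_X)$. So the twist
of $\Omega^1_X$ by $cK_X$ is not nef for any $c<1$.
\end{remark}

\subsection{Chern numbers and ampleness}

\proofof{Theorem \ref{A}(1)} The bundle $\sE=\Omega^1_X\otimes K_X$ is nef, with
$c_1(\sE)=(n+1)K_X$. In any characteristic, the Schur polynomials of degree $n$ of
a nef bundle are non-negative [FuL83]. As in [DPS94, 2.6], it follows from
Pieri's rule that every Chern monomial of $\sE$ of degree $n$ lies between $0$ and
$c_1(\sE)^n$. Now
$$c_i(\Omega^1_X)=\sum_{j=0}^i\binom{n-j}{i-j}c_j(\sE)(-K_X)^{i-j},$$
and $\sum_j\binom{n-j}{i-j}(n+1)^j\leq(i+1)(n+1)^i\leq(2n+2)^i$. Multiplying out
gives the bound on the Chern numbers. If $K_X^n=0$, they all vanish, and
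$\chi(\sO_X)=0$ by Riemann-Roch.

If $K_X^n>0$, then $K_X$ is big. Choose an ample divisor $A$ and a non-zero
section $s$ of $mK_X-A$ for some $m$. Let $j$ be the largest multiplicity of $s$
at a point of $X$. For a curve $f:C\to X$, the section ${\rm pr}_X^*s$ vanishes
along the graph of $f$ to some order $i\leq j$. Its leading term is a non-zero
section of $S^i(f^*\Omega^1_X)\otimes f^*(mK_X-A)$. By (\ref{two}),
$$0\leq2i\,K_X\cdot C+(mK_X-A)\cdot C\leq\big((m+2j)K_X-A\big)\cdot C.$$
So $(m+2j)K_X-A$ is nef, and $K_X$ is ample.
\qed

\section{Generically large fundamental groups}

Here $k$ is uncountable of characteristic $p>0$. We begin with an algebraic
version of Campana's comparison theorem [Ca95], in which finite covers replace
$L^2$ sections.

\begin{proposition}\label{comp} Let $X$ be a projective manifold with generically
large fundamental group, and $\sE$ a vector bundle on $X$. Suppose that
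$h^0(Y,\sE)\geq\deg(Y/X)$ for all covers $Y$. Then $\sE$ has a subsheaf with big
determinant.
\end{proposition}

\proof The subsheaf generated by $H^0(Y,\sE)$ descends to $X$ and increases with
$Y$. So for $Y$ large it is a fixed subsheaf $\sF\subset\sE$, of rank $r\geq1$. Put
$L=\det\sF$. Choose $r$ generically independent sections on $Y$. Wedging with
$r-1$ of them at a time embeds $H^0(Y,\sE)$ in $H^0(Y,L)^{\oplus r}$. Thus
$h^0(Y,L)\geq\deg(Y/X)/r$ along a cofinal tower of covers. The tower can be taken
countable, since $\pi_1(X)$ is topologically finitely generated.

Suppose that $L$ is not big. Then the ratios of sections of $L$ on $Y$ generate a
field of transcendence degree less than $n$. After replacing $X$ by a member of
the tower, we may assume that this degree is already maximal on $X$; the numbers
$h^0(Y,L)/\deg(Y/X)$ are still bounded away from zero. The ratios on each $Y$ are
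now algebraic over those on $X$. Through a very general point $x$ choose a curve
contracted by $|L|$, and let $C_x$ be its normalization. For every $Y$ in the
tower, the restriction of $H^0(Y,L)$ to each component of $C_x\times_XY$ then has
dimension at most one. These components all have the same degree $N_x(Y)$ over
$C_x$, and $N_x(Y)\to\infty$ because $\pi_1(X)$ is generically large. So vanishing
on the fiber over $x$ imposes at most $\deg(Y/X)/N_x(Y)$ conditions on $H^0(Y,L)$.

Let $B$ be the countable union of proper closed subsets which $x$ has to avoid. We
claim that every subvariety $Z\not\subset B$ contains a finite set
$\Sigma_Z\subset Z\setminus B$ with the following property: a section of $L$ on
any cover which vanishes over $\Sigma_Z$ vanishes over $Z$. We argue by induction
on $d=\dim Z$, the case $d=0$ being trivial. Let $A$ be ample. Choose more than
$L\cdot A^{d-1}\cdot Z$ prime divisors $Z_i\subset Z$, none contained in
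$B\cup{\rm Sing}\,Z$, and put $\Sigma_Z=\bigcup\Sigma_{Z_i}$. Let $Z'$ be a
component of the inverse image of $Z$, of degree $e$ over $Z$. The zero divisor of
a non-zero section of $L$ on $Z'$ has $A$-degree $e\,L\cdot A^{d-1}\cdot Z$, while
the inverse image of each $Z_i$ in $Z'$ has $A$-degree at least $e$. This proves
the claim.

Taking $Z=X$ we get
$$\frac{h^0(Y,L)}{\deg(Y/X)}\leq\sum_{x\in\Sigma_X}\frac1{N_x(Y)}\longrightarrow0,$$
a contradiction.
\qed

\noindent The next statement contains Theorem \ref{A}(2), since its first
condition is empty for $n\leq3$.

\begin{theorem}\label{gen} Let $X_n$ be a projective manifold with generically
large fundamental group and $\chi(\sO_X)\ne0$. Then $K_X$ is big in each of the
following cases:
\begin{enumerate}
\item $H^j(Y,W\sO_Y)$ is a finitely generated $W(k)$-module for all covers $Y$ and
all $3\leq j\leq n-1$;
\item $n=4$ and $\chi(\sO_X)>0$.
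\end{enumerate}
\end{theorem}

\proof In place of Hodge symmetry we use Ekedahl's Hodge-Witt numbers
$$h_W^{i,j}=m^{i,j}+T^{i,j}-2T^{i-1,j+1}+T^{i-2,j+2}$$
of a projective manifold $Y$. They have the following properties [Ek86, IV.3 and
VI.3]. The slope numbers $m^{i,j}$ and the domino numbers $T^{i,j}$ are
non-negative. One has $m^{i,j}=m^{j,i}$, and $T^{i,j}=0$ if $i<0$ or $j\leq1$.
Also $T^{0,j}=0$ if $H^j(Y,W\sO_Y)$ is finitely generated. Finally
$$h_W^{i,j}\leq h^j(Y,\Omega^i_Y),\qquad\chi(\sO_Y)=\sum_j(-1)^jh_W^{0,j},$$
the last equality being Crew's formula.

Thus $h_W^{0,j}=m^{0,j}+T^{0,j}\geq0$ and $h_W^{j,0}=m^{0,j}+T^{j-2,2}$. It follows
that $h_W^{0,j}\leq h^0(Y,\Omega^j_Y)$ if $j\leq2$ or $T^{0,j}=0$. The same
inequality holds for $j=n$ by Serre duality. Let $\sE=\bigoplus_j\Omega^j_X$. In
both cases of the theorem we obtain, for every cover $Y$,
$$h^0(Y,\sE)\geq|\chi(\sO_Y)|=\deg(Y/X)\,|\chi(\sO_X)|.$$
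By Proposition \ref{comp} some $\sF\subset\sE$ has big determinant. The manifold
$X$ is not uniruled, since $\bP^1$ is simply connected. So (\ref{mu}) shows that
$\frac{p\,\rk\sF}{p-1}K_X-\det\sF$ is pseudo-effective, and $K_X$ is big.
\qed

\begin{question} Does Theorem \ref{A}(2) hold in every dimension?
\end{question}

\noindent The only terms which the proof does not control are the $T^{0,j}$ with
$3\leq j\leq n-1$.

\section{Perfect subsheaves and tensor products}\label{slopes}

It remains to check that the classical arguments apply to a movable class. They
use only that effective divisors have non-negative degree.

\vskip.2cm
\proofof{Proposition \ref{hn}} Embed $\sE$ in $A^{\oplus N}$ for a line bundle $A$.
Then all perfect subsheaves have slope at most $\deg A$. Let $\mu$ be the supremum
of their slopes, and let $r$ be the largest rank in which $\mu$ is approached.
Saturation does not decrease degrees, so
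$$\deg(W+W')+\deg(W\cap W')\geq\deg W+\deg W'.$$
If $W$ and $W'$ have rank $r$ and slope greater than $\mu-\varepsilon$, it follows
that $\mu(W+W')>\mu-2\varepsilon$. For small $\varepsilon$ the maximality of $r$
forces $W=W'$. So $\mu$ is attained by a perfect subsheaf of rank $r$. By the same
inequality this subsheaf contains every other one of slope $\mu$. We pass to the
quotient, after a Frobenius pull-back, and repeat. This proves (1). Statement (2)
and the assertions on $F^*\sE$ and $\sE^*$ are formal.

For the rest of (3) it is enough to show that $\sE\otimes\sE'$ is strongly
semi-stable when $\sE$ and $\sE'$ are. Indeed $S^q\sE$ and $\bigwedge^q\sE$ are
then quotients of a strongly semi-stable sheaf of the same slope, and the general
case follows by filtering.

We follow [RR84]. Let $W$ be a perfect subsheaf of $\sE\otimes\sE'$, and consider
its Pl\"ucker point over the perfect closure of $k(Y)$, under the product of the
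two special linear groups. If this point is unstable, Kempf's optimal flags are
rational over that perfect field. After a Frobenius pull-back they are filtrations
$\sE_1\subset\sE_2\subset\ldots$ of $\sE$ and $\sE'_1\subset\sE'_2\subset\ldots$ of
$\sE'$ by saturated subsheaves, and $W$ is a subsheaf as well. If the point is
semi-stable we take the trivial filtrations. By [RR84, 1.12], a semi-invariant of
the Levi subgroup does not vanish on the associated graded point. It defines a
non-zero map
$$(\det W)^{N}\to\bigotimes_i(\det{\rm gr}_i\sE)^{a_i}\otimes
\bigotimes_j(\det{\rm gr}_j\sE')^{b_j},$$
where $N>0$, the sequences $(a_i)$ and $(b_j)$ are decreasing, and
$$\sum a_i\,\rk{\rm gr}_i\sE=\sum b_j\,\rk{\rm gr}_j\sE'=N\,\rk W.$$
Take degrees and sum by parts, using $\mu(\sE_i)\leq\mu(\sE)$ and
$\mu(\sE'_j)\leq\mu(\sE')$. This gives $\mu(W)\leq\mu(\sE)+\mu(\sE')$.
\qed

\end{document}
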